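\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{ThmIntro}{Theorem}
\newtheorem{CorIntro}[ThmIntro]{Corollary}
\newtheorem{RemIntro}[ThmIntro]{Remark}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\widetilde\partial}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Bubble towers in arbitrary planar domains]{Lane--Emden problems with large exponents: towers of singular Liouville bubbles in arbitrary planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for $-\Delta u=|u|^{p-1}u$ in a smooth bounded planar domain as $p\to+\infty$. We show that the towers of regular and singular Liouville bubbles, first observed for radial solutions in the disc, exist in every domain and with any number of nodal regions. Up to an error $e^{-cp}$, they are obtained by composing a radial solution with the Green function. Conversely, without any energy bound, we prove that every family of solutions with isolated concentration points consists of such towers, located at a critical point of a Kirchhoff--Routh function. We also obtain local uniqueness at nondegenerate critical points and the exact Morse index. In a convex domain there is, up to sign, exactly one single tower of each height.
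\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\IR^2$ be a smooth bounded domain. We study, for large $p$, the sign-changing solutions of
\begin{equation}\tag{$\mathcal P_p$}\label{P}
-\Delta u=|u|^{p-1}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}

In the unit disc, Grossi, Grumiau and Pacella \cite{GGP} discovered that the radial solution with two nodal regions looks like a tower of two different bubbles. The inner one solves the Liouville equation and the outer one solves a singular Liouville equation. They also computed the limits of the extrema, of the energy and of a power of the nodal radius. Ianni and Salda\~na \cite{IS} extended this to any number of nodal regions.

To recall their result, let $U_m=U_{m,p}$ be the radial solution of the equation in $\IR^2$ whose $m$-th zero is $r=1$, with $U_m'(1)<0$. Define $a_0=1$, $a_{j+1}>1$ and $\gamma_m$ by
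\begin{equation}\label{aj}
\log\frac{a_{j+1}-1}{a_j+1}=\frac1{a_{j+1}-1}+\frac1{a_j+1},\qquad
\gamma_m=2(a_{m-1}+1)e^{\frac1{a_{m-1}+1}} .
\end{equation}
By \cite{IS}, where $\theta_j=2a_j$,
\begin{equation}\label{gamma}
\gamma_{m,p}:=-pU_m'(1)\to\gamma_m .
\end{equation}
Moreover, in the nodal regions, numbered $j=0,\dots,m-1$ from the centre, suitable rescalings of $U_m$ converge to radial solutions of
\[
-\Delta v=e^v-4\pi(a_j-1)\delta_0\ \text{ in }\IR^2,\qquad\int_{\IR^2}e^v=8\pi a_j .
\]

Outside the disc, towers have been found only under symmetry assumptions. De Marchis, Ianni and Pacella \cite{DIP1,DIP2} obtained towers of two bubbles in domains invariant under a sufficiently large group of rotations. Wang, Wei, Wu and Zhao \cite{WWWZ} recently proved that these have the same limiting extrema and energy as in \cite{GGP}. They also gave a bubble tree decomposition under a mass bound, with necessary conditions on the tree. Pistoia and Ricciardi \cite{PR} constructed towers of any height when $\Omega=-\Omega$. In the remarks following their main theorem they conjectured that towers exist in a general domain, at nondegenerate critical points of the Robin function. They also raised the problems of characterizing these solutions and of proving their local uniqueness.

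Here we remove the symmetry, and for existence we need no nondegeneracy either. We write the Green function, normalized by $-\Delta_xG=2\pi\delta_z$, as
\[
G(x,z)=-\log|x-z|+H(x,z),
\]
and we set $R(x)=H(x,x)$ and $\beta=\frac2{p-1}$. With this sign the Robin function $R$ tends to $-\infty$ at $\partial\Omega$.

\begin{ThmIntro}\label{T1}
Let $\Omega$ be any smooth bounded planar domain and $m\ge1$. There is $c>0$ such that, for all large $p$, \eqref{P} has a solution $u_{m,p}$ satisfying
\begin{equation}\label{transplant}
\Big\|u_{m,p}-e^{-\beta R(\xi_p)}\,U_m\big(e^{-G(\cdot,\xi_p)}\big)\Big\|_{L^\infty(\Omega)}\le e^{-cp},
\end{equation}
where $R(\xi_p)\to\max_\Omega R$ and $|\nabla R(\xi_p)|\le e^{-cp}$. This solution has exactly $m$ nodal regions, separated by $m-1$ smooth nested closed curves which surround $\xi_p$ and whose diameters tend to $0$. Moreover $pu_{m,p}-\gamma_mG(\cdot,\xi_p)\to0$ in $C^1$ away from $\xi_p$, and
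\[
p\int_\Omega|\nabla u_{m,p}|^2\to\frac\pi2\gamma_m^2 .
\]
\end{ThmIntro}

Since the error in \eqref{transplant} is $o(1/p)$, the limit profiles and constants of the radial case carry over to $\Omega$. For $m=2$ the extrema have limiting moduli $2.46\ldots$ and $1.17\ldots$ and the energy tends to $332.3\ldots$, as in \cite{GGP}. (The coefficient of the Green function printed in \cite[Theorem 2]{GGP} differs from $\gamma_2$. The value in \cite{IS} is the one confirmed in Section~\ref{S2}.)

Theorem~\ref{T1} follows from a result on several towers. A \emph{type} is a list of heights $m_1,\dots,m_k\ge1$ and signs $\kappa_1,\dots,\kappa_k$. On the set $\OO$ of $k$-tuples of distinct points of $\Omega$ we consider the Kirchhoff--Routh function
\[
K(\xi)=\sum_i\gamma_{m_i}^2R(\xi_i)+\sum_{i\ne j}\kappa_i\kappa_j\gamma_{m_i}\gamma_{m_j}G(\xi_i,\xi_j).
\]
For $\xi\in\OO$, let $\W_\xi$ be the function \eqref{ansatz} below. It is obtained by gluing rescaled copies of $\kappa_iU_{m_i}$, centred at $\xi_i$, to a sum of Green functions.

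\begin{ThmIntro}\label{T2}
Fix a type and a smooth connected open set $\D\Subset\OO$. For large $p$ there are functions $K_p$, with $K_p\to K$ in $C^2(\overline\D)$, and a family $(u_{p,\xi})_{\xi\in\overline\D}$ in $H^1_0(\Omega)$, with $\|u_{p,\xi}-\W_\xi\|_\infty\le e^{-cp}$, such that:
\begin{itemize}
\item[$i)$] $u_{p,\xi}$ solves \eqref{P} if and only if $\nabla K_p(\xi)=0$;
\item[$ii)$] in that case its nullity equals that of $D^2K_p(\xi)$, and its Morse index is
\[
\sum_{i=1}^k(4m_i^2-m_i-2)+\#\{\text{positive eigenvalues of }D^2K_p(\xi)\}.
\]
\end{itemize}
\end{ThmIntro}

For instance, if $k=2$ and $\kappa_1=-\kappa_2$, then $K\to-\infty$ at $\partial\OO$. Hence every domain carries a pair of opposite towers of arbitrary heights.

Next we show that there are no other solutions with isolated concentration points.

\begin{ThmIntro}\label{T3}
Let $u_p\not\equiv0$ solve \eqref{P} along a sequence $p\to+\infty$. Assume that there are points $x_{1,p},\dots,x_{n,p}$, converging to distinct points of $\overline\Omega$, such that
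\begin{equation}\tag{$I$}\label{I}
p\,\min_i|x-x_{i,p}|^2\,|u_p(x)|^{p-1}\le C\quad\text{in }\Omega .
\end{equation}
Then, along a subsequence, $u_p=u_{p,\xi_p}$ for a fixed type with $k\le n$, and $\xi_p$ converges to a critical point of $K$ in $\OO$.
\end{ThmIntro}

\begin{CorIntro}\label{C4}
$i)$ Let $\xi^*$ be a nondegenerate critical point of $K$. For large $p$, exactly one of the $u_{p,\xi}$ with $\xi$ near $\xi^*$ solves \eqref{P}, and it is nondegenerate.

$ii)$ Let $\Omega$ be convex. For each $m$ and large $p$, $u_{m,p}$ is nondegenerate and has Morse index $4m^2-m-2$. Given $\Lambda>0$, for large $p$ every nontrivial solution such that $p|x-x_0|^2|u(x)|^{p-1}\le\Lambda$ in $\Omega$ for some $x_0\in\overline\Omega$ is one of the $\pm u_{m,p}$.
\end{CorIntro}

\begin{RemIntro}
Condition \eqref{I} is also necessary, since every $u_{p,\xi}$ satisfies it. For solutions with $p\int|\nabla u_p|^2\le C$, the inequality in \eqref{I} always holds, along a subsequence, for suitable points \cite[Proposition 2.2]{DIP2}. So the only such families not covered by Theorem~\ref{T3} are those in which some of these points collide. This does happen: Battaglia, Ianni and Pistoia \cite{BIP} constructed clusters in symmetric domains. We do not treat clusters.
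\end{RemIntro}

When all $m_i=1$, existence is due to Esposito, Musso and Pistoia \cite{EMP1,EMP2}. For local uniqueness and the Morse index in that case see \cite{DGIP,GILY,ILY} and, for two opposite peaks in the disc, \cite{CLZ}. The number $4m^2-m-2$ is the Morse index of $U_m$ in the disc, computed in \cite{DIP3} for $m=2$ and in \cite{ADI} in general.

We use a Lyapunov--Schmidt reduction, as in \cite{EMP1}. The constructions in \cite{EMP1,PR} expand each bubble in powers of $1/p$. We use instead the exact solution $U_m$ as a single block, with a single centre. The error is then of order $e^{-cp}$, while an elementary argument bounds the inverse of the linearized operator by $e^{C\sqrt p}$.

Several ingredients come from earlier work. The composition in \eqref{transplant} is the classical harmonic transplantation (see \cite{BF}). The limiting eigenvalues $-a_j^2$ appear in \cite{DIP3,ADI}. Differentiation in moving coordinates is a known device (see e.g.\ \cite{CCD}). In Section~\ref{S5} we use a weighted blow-up argument as in \cite{PaRi}, and a comparison with exact radial solutions in the spirit of \cite{DT}.

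Section~\ref{S2} describes how a tower forms. Section~\ref{S3} introduces the approximate solution and studies the linearized operator. Theorems~\ref{T1} and~\ref{T2} are proved in Section~\ref{S4}, and Theorem~\ref{T3} and Corollary~\ref{C4} in Section~\ref{S5}. Throughout, $f(u)=|u|^{p-1}u$, and a quantity is called \emph{negligible} if it is $O(e^{-cp})$ for some $c>0$.

\section{Preliminary estimates on a single tower}\label{S2}

\subsection{The exponents $a_j$}
Bounds of the following kind appear in \cite{IS,PR}.

\begin{Lem}\label{Laj}
For $j\ge1$ we have $4j+1<a_j<4j+2$.
\end{Lem}

\begin{proof}
Put $x=a_{j+1}-1$, $y=a_j+1\ge2$ and $d=x-y$. The function $\log\frac xy-\frac1x-\frac1y$ increases with $x$, is negative at $x=y$ and is positive at $x=y+3$. So $0<d<3$. From
\[
\frac{2d}{x+y}<\log\frac xy=\frac{x+y}{xy}<\frac{d(x+y)}{2xy}
\]
we get $2<d<2+\frac{d^2}{2xy}$. Since $a_{j+1}-a_j=d+2$, we have $y\ge4j+2$ and $x\ge4j+4$. Hence
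\[
0<a_{j+1}-a_j-4<\frac9{8(2j+1)(2j+2)} .
\]
The sum over $j\ge0$ of the right-hand sides is $\frac98\log2<1$.
\end{proof}

We use the following classification \cite{CL,PT}. Let $a=1$, or let $a>1$ be noninteger. If $-\Delta v=|x|^{2a-2}e^v$ in $\IR^2$ and $\int|x|^{2a-2}e^v<\infty$, then
\begin{equation}\label{class}
e^v=\frac{8a^2\lambda}{(1+\lambda|x-x_0|^{2a})^2}\quad\text{for some }\lambda>0,\qquad\text{with }x_0=0\text{ if }a>1 .
\end{equation}

\subsection{Formation of a tower}
Let $-\Delta u=f(u)$ in a disc centred at $0$. We use the coordinates $(t,\theta)$, $t=\log r$, and a bar denotes the mean in $\theta$. Set
\[
y=r^\beta u,\quad Y=\bar y,\quad A=\frac{Y'}\beta,\quad V=pr^2|u|^{p-1}=p|y|^{p-1},\quad\Theta=p|Y|^{p-1}.
\]
Then $(\partial_t-\beta)^2y+y_{\theta\theta}+f(y)=0$, and therefore
\begin{equation}\label{ode}
Y'=\beta A,\qquad A'=\beta(2A-Y)-\beta^{-1}\overline{f(y)},\qquad\bar u_t=\beta r^{-\beta}(A-Y).
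\end{equation}
Without the nonlinear term, and in the variable $\tau=\beta t$, the solution with initial value $(1,-a)$ is
\[
Y_a(\tau)=e^\tau\big(1-(a+1)\tau\big),\qquad A_a=Y_a'\le-a\quad(\tau\ge0).
\]
By \eqref{aj}, $Y_{a_j}$ reaches $-1$ at $\tau=\log\frac{a_{j+1}-1}{a_j+1}$, and there $A_{a_j}=-a_{j+1}$. Also, at the zero of $Y_{a_{m-1}}$ we have $A_{a_{m-1}}=-\gamma_m/2$.

\begin{Prop}\label{tower}
Let $u=u_p$ solve the equation in $\{r\le e^T\}$, $T=T_p$, with $u(0)=\max|u|$. Put $\mu^{-2}=pu(0)^{p-1}$ and assume that
\[
T-\log\mu\to+\infty,\qquad V+p|y-Y|\le C,\qquad\Theta(T)\to0 .
\]
Then, along a subsequence, there are $m\ge1$ and $t_0=\log(\sqrt8\mu)<t_1<\dots<t_{m-1}<T$, with diverging gaps and $T-t_0\le Cp$, such that:
\begin{itemize}
\item[$(a)$] $V(t_j+t,\theta)\to2a_j^2\sech^2(a_jt)$ locally uniformly, $V\to0$ uniformly as $\min_j|t-t_j|\to\infty$, and $\int_{-\infty}^T\max_\theta V\,dt\le C$;
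\item[$(b)$] $Y>0$ for $t\le t_0$, and $Y\to(-1)^j$ at bounded distance from $t_j$. For $L$ and $p$ large, $(-1)^jA\le-\frac12$ on the neck $[t_j+L,t_{j+1}-L]$, the last neck being $[t_{m-1}+L,T]$;
\item[$(c)$] if $t\le T$ and $t-t_{m-1}\to+\infty$, then, with $a=a_{m-1}$,
\[
(-1)^{m-1}(Y,A)(t)=(Y_a,A_a)\big(\beta(t-t_{m-1})\big)+o(1).
\]
\end{itemize}
\end{Prop}

\begin{proof}
For large $p$ we have $|y|\le1$, so $\beta^{-1}|f(y)|\le V$. Distinguishing the cases $|Y|\le\frac12$ and $|Y|>\frac12$, we also get $V\le C\Theta+o(p^{-2})$.

\emph{Step 1: limits.} Let $t^*$ be such that $\Theta(t^*)\ge c>0$ and $A(t^*)$ is bounded. By \eqref{ode}, $A$ is bounded at bounded distance from $t^*$. So $p(y-Y(t^*))$ is bounded there, and $\Theta$ stays away from $0$. In particular $T-t^*\to\infty$. By elliptic estimates $\log V(t^*+\cdot)\to w$ in $C^1_{\rm loc}$ on the cylinder, where
\[
-\Delta w=e^w,\qquad 2\,\mathrm{sign}\,Y(t^*)\,A(t^*+\cdot)\to\bar w' .
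\]
The functions $w$ and $|w-\bar w|$ are bounded above, and $\bar w''\le-e^{\bar w}$. Hence $\bar w'$ is eventually negative, and $e^w$ is integrable on $\{t>0\}$.

\emph{Step 2: the first bubble.} The functions $p(u(\mu x)/u(0)-1)$ are nonpositive, vanish at $0$, and have Laplacian bounded by $1$. By Harnack's inequality they converge in $C^1_{\rm loc}(\IR^2)$ to a solution $v\le v(0)=0$ of $-\Delta v=e^v$. It has finite mass by Step 1, so $v=-2\log(1+|x|^2/8)$ by \eqref{class}. This is the limit in $(a)$ for $j=0$. For $t\le t_0$ we have $V\le8e^{2(t-t_0)}$ and $u=u(0)(1+O(1/p))$.

\emph{Step 3: a neck.} Suppose that $t_j$ has been found. Write $a=a_j$ and, changing sign if necessary, assume $Y(t_j)\to1$. Let $t'=t_j+L_p$, with $L_p\to\infty$ so slowly that $\log V(t_j+\cdot)$ is still $o(1)$-close to its limit on $[-L_p,L_p]$ and $(Y,A,\Theta)(t')\to(1,-a,0)$. Fix a small $\eta>0$. Let $t''$ be the first time after $t'$ at which $Y<0$ and $\Theta=\eta$, and let $t''=T$ if there is none.

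Let $t\le t''$ be such that $A\le-\frac12$ on $[t',t]$. On this interval $Y$ decreases, $\beta(t-t')\le4$, and $|(\log\Theta)'|=2|A|/|Y|\ge1$. Thus $\Theta$ decays exponentially while $Y>0$ and grows exponentially afterwards. This gives
\[
\int_{t'}^t\Theta\le\Theta(t')+\Theta(t)1_{\{Y(t)<0\}} .
\]
Variation of constants in \eqref{ode} now yields
\begin{equation}\label{neck}
\big|(Y,A)(t)-(Y_a,A_a)(\beta(t-t_j))\big|\le o(1)+C\Theta(t)1_{\{Y(t)<0\}} .
\end{equation}
Since $A_a\le-1$ and $\eta$ is small, by continuity $A\le-\frac12$ and \eqref{neck} hold on all of $[t',t'']$. If $t''=T$, we stop with $m=j+1$, and \eqref{neck} gives $(c)$.

\emph{Step 4: the next bubble.} If $t''<T$, let $w$ be the limit of Step 1 at $t^*=t''$. For fixed $L$ we have $Y(t''-L)\to-1$ and $\Theta(t''-L)\le\eta e^{-L}$. Using \eqref{neck} at $t''-L$ for large $L$, we find that $Y_a(\lim\beta(t''-t_j))=-1$, and then that $\bar w'(-L)=2a_{j+1}+O(e^{-L})$. So $v=w-2a_{j+1}t$, as a function of $x=e^{t+i\theta}$, is bounded near $0$. It therefore solves $-\Delta v=|x|^{2a_{j+1}-2}e^v$ in $\IR^2$, with finite mass. By Lemma~\ref{Laj} and \eqref{class}, $e^w$ is a translate of $2a_{j+1}^2\sech^2(a_{j+1}t)$. This defines $t_{j+1}$.

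The process stops because $2a_j^2\le C$. The remaining assertions follow from the bounds on the necks.
\end{proof}

\subsection{The radial solutions}
For $u=U_m$, the quantity $\frac12(A^2+Y^2)+\frac{|Y|^{p+1}}{\beta^2(p+1)}$ has derivative $2\beta A^2\ge0$. It is bounded at $t=0$ by \eqref{gamma}. Hence $V\le C$ for $t\le0$. Moreover $|U_m(0)|=\max|U_m|$, and $|U_m(0)|^{p-1}$ is at least the first Dirichlet eigenvalue of the disc.

So Proposition~\ref{tower} applies to $\pm U_m$ with $T=0$. Counting zeros, we see that there are exactly $m$ bubbles, so no subsequence is needed. From $t_0\ge-Cp$ and $\int V\le C$ we get, on bounded sets,
\begin{equation}\label{Ubounds}
|U_m|\le C,\qquad p(r+\mu)|U_m'(r)|\le C .
\end{equation}

By $(c)$ and $Y(0)=0$, if $b>0$ is small then $|U_m|\le\frac14$ for $-3bp\le t\le0$. Integrating $\partial_t^2U_m=-r^2f(U_m)$ from $t=0$ in both directions, we obtain for every fixed $L$
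\begin{equation}\label{tail}
\partial_t^l\Big(U_m+\frac{\gamma_{m,p}}p\,t\Big)=O(2^{-p})\qquad\text{for }-3bp\le t\le L,\quad0\le l\le3 .
\end{equation}

The next lemma is the source of all the factors $e^{C\sqrt p}$.

\begin{Lem}\label{gron}
Let $g''+Pg=h$ on $(-\infty,T]$, with $g,g'=O(e^{2t})$ as $t\to-\infty$. Assume that $T-t_*\le Cp$, that $|P|\le Ce^{2(t-t_*)}$ for $t\le t_*$, that $\int_{t_*}^T|P|\le C$, and that $|h|\le\eta\min(1,e^{2(t-t_*)})$. Then $|g|+|g'|\le\eta e^{C'\sqrt p}$.
\end{Lem}

\begin{proof}
For $t\le t_*$, Gronwall's lemma applied to $g(t)=\int_{-\infty}^t(t-s)(h-Pg)\,ds$ gives $|g|+|g'|\le C\eta$. For $t\ge t_*$, the function $N=(g'^2+g^2/p)^{1/2}$ satisfies $N'\le(p^{-1/2}+p^{1/2}|P|)N+\eta$. We conclude by integrating.
\end{proof}

\section{Estimates on the linearized operator}\label{S3}

\subsection{The approximate solution}
Fix a type and $\D$. All estimates are uniform for $\xi$ in a neighbourhood of $\overline\D$. Choose $\delta>0$ such that the discs $B_{3\delta}(\xi_i)$ are disjoint and contained in $\Omega$. Put $B_i=B_\delta(\xi_i)$, $r_i=|x-\xi_i|$ and $d=\min_ir_i$. For $s\in\IR^k$ let
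\[
u_i(x)=\kappa_ie^{-\beta s_i}U_{m_i}(e^{-s_i}r_i),\qquad
\Gamma_i=\kappa_i\gamma_{m_i,p}e^{-\beta s_i},\qquad
\G=\frac1p\sum_j\Gamma_jG(\cdot,\xi_j).
\]
Each $u_i$ is an exact solution of the equation. We determine $s=s(\xi)$ by
\begin{equation}\label{match}
s_i=R(\xi_i)+\sum_{j\ne i}\frac{\Gamma_j}{\Gamma_i}G(\xi_i,\xi_j),\qquad i=1,\dots,k .
\end{equation}
On any fixed large ball, the right-hand side is a contraction in $s$ with constant $O(1/p)$. So $s(\xi)$ is well defined, smooth, and bounded together with its derivatives. In particular $\Gamma_i\to\kappa_i\gamma_{m_i}$ in $C^1(\overline\D)$.

Let $\rho=e^{-bp}$ with $b$ small. By \eqref{tail} and \eqref{match}, for $\rho\le r_i\le\delta$ we have
\begin{equation}\label{mismatch}
\G-u_i=h_i/p+O(2^{-p}),
\end{equation}
where $h_i$ is harmonic and bounded in $B_i$ and $h_i(\xi_i)=0$. Let $\chi$ be a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $\chi_i=\chi(r_i/\rho)$, set
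\begin{equation}\label{ansatz}
\W=\W_\xi=\sum_i\chi_iu_i+\Big(1-\sum_i\chi_i\Big)\G .
\end{equation}
For $b$ small, $|\W|\le\frac12$ where $d\ge\rho$. By \eqref{mismatch}, decreasing $b$ changes $\W$ only by a negligible amount.

Define
\[
\eps_i^{-2}=p|U_{m_i}(0)|^{p-1},\qquad\sigma_i=\frac1{r_i^2+\eps_i^2},\qquad\sigma=\sum_i\sigma_i,\qquad\|h\|_*=\sup_\Omega\frac{|h|}\sigma .
\]
The numbers $\eps_i$ do not depend on $\xi$, and $\int_\Omega\sigma\le Cp$. By Section~\ref{S2}, $f'(\W)\le C\sigma$. Distinguishing the cases $|\W|\le\frac12$ and $|\W|>\frac12$, we deduce
\begin{equation}\label{fpp}
f'(\W+\psi)\le C\sigma,\qquad|f''(\W+\psi)|\le Cp\,\sigma\qquad\text{if }\|\psi\|_\infty\le1/p .
\end{equation}

We differentiate with respect to $\xi$ in a moving frame. Given $i$ and $\alpha\in\{1,2\}$, let
\[
\md=\partial_{\xi_i^\alpha}+\vartheta\,\partial_{x_\alpha},
\]
where $\vartheta$ is a cut-off equal to $1$ in $B_i$ and supported in $B_{2\delta}(\xi_i)$. In each $B_j$, $\md$ annihilates every function of $x-\xi_j$.

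\begin{Lem}\label{error}
Let $E=\Delta\W+f(\W)$. Then $\|E\|_*$ and $\|\md E\|_*$ are negligible, and $|\md\W|\le C$.
\end{Lem}

\begin{proof}
$E$ vanishes where $d<\rho$. Where $d\ge\rho$, $f(\W)=O(2^{-p})$. There $\Delta\W$ is supported in the annuli $\rho\le r_i\le2\rho$, where it equals $\Delta(\chi_i(u_i-\G))$. By \eqref{mismatch} and \eqref{tail} this is $O(\rho^{-2}(\rho+2^{-p}))$, while $\sigma\ge c\rho^{-2}$.

In $B_j$, $\md$ acts only on $s$ and on the regular parts of the Green functions. So $|\md\W|\le C$ by \eqref{Ubounds}. Moreover \eqref{mismatch} can be differentiated, and $\md h_j$ is again harmonic, bounded and zero at $\xi_j$. Hence the same bounds hold for $\md E$.
\end{proof}

\subsection{Invertibility and index}
Fix a smooth function $\zeta\ge0$, $\zeta\not\equiv0$, supported in $(1,2)$, and put
\[
Z_i^\alpha=\eps_i^{-2}\zeta\Big(\frac{r_i}{\eps_i}\Big)\frac{(x-\xi_i)_\alpha}{r_i},\qquad
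X_\xi=\Big\{\phi\in H^1_0(\Omega):\int_\Omega Z_i^\alpha\phi=0\ \text{ for all }i,\alpha\Big\}.
\]
Since $\W_\xi$ is radial on the support of each $Z_i^\alpha$, it belongs to $X_\xi$.

\begin{Prop}\label{linear}
Let $q=f'(\W+\psi)$ with $\|\psi\|_\infty\le e^{-p^{2/3}}$. For large $p$, the form $Q(\phi)=\int(|\nabla\phi|^2-q\phi^2)$ is nondegenerate on $X_\xi$ and has index $N=\sum_i(4m_i^2-m_i-2)$ there. For every bounded $h$, the problem
\[
-\Delta\phi-q\phi=h+\sum c_i^\alpha Z_i^\alpha,\qquad\phi\in X_\xi,
\]
has a unique solution $(\phi,c)$, and $|\phi|+\sigma^{-1/2}|\nabla\phi|\le e^{C\sqrt p}\|h\|_*$.
\end{Prop}

\begin{proof}
Let $\|\phi\|_\sigma^2=\int\sigma\phi^2$ and $\lambda_p=e^{-C_0\sqrt p}$, with $C_0$ large. We claim that $X_\xi$ contains a subspace of dimension $N$ on which $Q\le-\lambda_p\|\cdot\|_\sigma^2$, and a subspace of codimension at most $N$ on which $Q\ge\lambda_p\|\cdot\|_\sigma^2$.

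By \eqref{fpp} we may replace $q$ by $\sum_i1_{B_i}f'(u_i)$, since the difference has $\|\cdot\|_*$-norm at most $Cpe^{-p^{2/3}}$. Outside the discs $B_i$ the form is then coercive, by Poincar\'e's inequality. So it suffices to work in one disc $B_i$, where $\sigma$ is comparable to $\sigma_i$. We look for the negative subspace in $H^1_0(B_i)$ and for the positive one in $H^1(B_i)$.

We drop the index $i$, put $T=\log\delta$, and use the notation of Section~\ref{S2} for the radial solution $u=u_i$. The Fourier modes $g(t)\cos n\theta$ and $g(t)\sin n\theta$ decouple, and on each of them the two forms are proportional to
\[
Q_n(g)=\int_{-\infty}^T\big(g'^2+(n^2-V)g^2\big)\,dt,\qquad\int_{-\infty}^Tr^2\sigma_i\,g^2\,dt .
\]
Note that $r^2\sigma_i\le1$. The constraints involve only the modes with $n=1$.

\emph{Step 1: the modes $n\ge1$.} The operator $-\frac{d^2}{dt^2}-2a^2\sech^2(at)$ on $\IR$ has exactly one negative eigenvalue, namely $-a^2$, with eigenfunction $\sech(at)$.

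For each $j$ with $a_j>n$, take a fixed truncation of $\sech(a_j(t-t_j))$. These functions have disjoint supports. They satisfy the constraints, because $j\ge1$. By $(a)$ and Lemma~\ref{Laj}, $Q_n\le-c\int g^2$ on their span.

For the lower bound, choose $\psi_0,\dots,\psi_m$ with $\sum\psi_j^2=1$ and $\|\psi_j'\|_\infty\to0$. For $j<m$ we require $\psi_j=1$ on $|t-t_j|\le L_p$ and $\psi_j=0$ on $|t-t_j|\ge2L_p$, where $L_p\to\infty$ slowly. Then
\[
Q_n(g)=\sum_jQ_n(\psi_jg)-o(1)\int g^2 .
\]
In $Q_n(\psi_jg)$ we may replace $V$ by $2a_j^2\sech^2(a_j(t-t_j))$ if $j<m$, and by $0$ if $j=m$. Each term is then at least $c\int(\psi_jg)^2$, uniformly in $n$, for the following reasons.
\begin{itemize}
\item If $j=m$ or $n>a_j$, this is immediate.
\item If $n<a_j$, it holds once we impose that $\psi_jg$ be orthogonal to $\sech(a_j(t-t_j))$.
\item By Lemma~\ref{Laj}, the only remaining case is $n=1=a_0$. The limit form is nonnegative, with a spectral gap above its kernel, which is spanned by $\sech(t-t_0)$. The constraint makes $\psi_0g$ orthogonal to a fixed nonnegative bump centred at bounded distance from $t_0$. This bump has positive product with $\sech(t-t_0)$, and coercivity follows.
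\end{itemize}
Counting sines and cosines, both the number of negative directions and the number of conditions imposed equal $\sum_{j=1}^{m-1}2(4j+1)$.

\emph{Step 2: the mode $n=0$.} Let $g_\lambda$ solve $g''+(V+\lambda r^2\sigma_i)g=0$, be regular at the origin, and satisfy $g_\lambda(-\infty)=1$. By scaling invariance,
\[
g_0=\frac{\beta u+u_t}{\beta u(\xi_i)}=\frac{e^{-\beta t}A}{u(\xi_i)} .
\]
By \eqref{ode}, at a zero of $A$ the derivative $A'$ has the sign of $-Y$. So $A$ vanishes exactly once in each nodal interval of $Y$. By \eqref{tail}, on bounded intervals we have
\[
\beta u+u_t=-\frac\Gamma p\,(1+O(1/p)),\qquad(\beta u+u_t)_t=-\frac{\beta\Gamma}p+O(2^{-p}).
\]
Hence $g_0$ has exactly $m$ zeros in $(-\infty,T)$, $|g_0(T)|\ge c$, and $g_0'(T)=\beta(1+o(1))g_0(T)$. In particular $g_0(T)g_0'(T)>0$. By Sturm's oscillation theorem, the Dirichlet problem and the Neumann problem at $T$ both have exactly $m$ negative eigenvalues $\lambda$.

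Since $|g_0|\le C$, Lemma~\ref{gron} gives $|g_\lambda-g_0|+|g_\lambda'-g_0'|\le|\lambda|e^{C\sqrt p}$ for $|\lambda|\le1/p$. So neither problem has an eigenvalue with $|\lambda|\le e^{-C'\sqrt p}$, if $C'$ is large. We take the span of the first $m$ Dirichlet eigenfunctions, and the orthogonal complement of the first $m$ Neumann eigenfunctions. Since
\[
m+\sum_{j=1}^{m-1}2(4j+1)=4m^2-m-2,
\]
the claim is proved.

\emph{Step 3: conclusion.} By the min-max principle, $Q$ has on $X_\xi$ exactly $N$ negative eigenvalues relative to $\|\cdot\|_\sigma^2$, and none in $(-\lambda_p,\lambda_p)$. This gives unique solvability and
\[
\|\phi\|_\sigma\le\lambda_p^{-1}\|h/\sigma\|_\sigma\le C\sqrt p\,\lambda_p^{-1}\|h\|_* .
\]
Testing the equation with $\eps_i^2Z_i^\alpha$ gives $|c|\le C(\|\phi\|_\sigma+\|h\|_*)$. Finally $q+|Z_i^\alpha|\le C\sigma$, so elliptic estimates on discs of radius comparable to $\sigma(x)^{-1/2}$ give the pointwise bound.
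\end{proof}

\section{Reduction and proofs of Theorem~\ref{T1} and Theorem~\ref{T2}}\label{S4}

\begin{Prop}\label{reduction}
For large $p$ there is exactly one $\phi\in X_\xi$ with $\|\phi\|_\infty\le e^{-p^{2/3}}$ such that $u=u_{p,\xi}:=\W_\xi+\phi$ satisfies
\begin{equation}\label{proj}
-\Delta u-f(u)=\sum c_i^\alpha Z_i^\alpha
\end{equation}
for some constants $c_i^\alpha$. The map $\xi\mapsto(u,c)$ is $C^2$. The functions $\phi$ and $\md\phi$, as well as $\sigma^{-1/2}$ times their gradients, are uniformly negligible.
\end{Prop}

\begin{proof}
Let $\mathcal T$ be the solution operator of Proposition~\ref{linear} for $q=f'(\W)$. We must solve
\[
\phi=\mathcal T\big(E+f(\W+\phi)-f(\W)-f'(\W)\phi\big).
\]
By \eqref{fpp}, on the given ball the right-hand side has Lipschitz constant at most $Cpe^{C\sqrt p-p^{2/3}}$, which tends to $0$. Its value at $\phi=0$ is negligible by Lemma~\ref{error}. This gives existence, uniqueness and the estimate on $\phi$. Smoothness in $\xi$ follows from the implicit function theorem, applied to \eqref{proj} and the constraints, and from Proposition~\ref{linear} with $q=f'(u)$.

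Differentiating the constraints shows that $\md\phi\in X_\xi$. Since $\md Z_j^{\alpha'}=0$, we also have
\begin{align*}
-\Delta\md\phi-f'(u)\md\phi={}&\md E+\big(f'(u)-f'(\W)\big)\md\W\\
&-(\Delta\vartheta)\partial_\alpha\phi-2\nabla\vartheta\cdot\nabla\partial_\alpha\phi+\sum(\md c_j^{\alpha'})Z_j^{\alpha'} .
\end{align*}
Near the support of $\nabla\vartheta$, the function $\Delta\phi=-f(u)$ is negligible in $C^1$, so $\phi$ is negligible in $C^2$ on that support. By Lemma~\ref{error} and \eqref{fpp}, the first four terms on the right are negligible in $\|\cdot\|_*$. Proposition~\ref{linear} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
For $u=u_{p,\xi}$ let
\[
F(\xi)=\int_\Omega\Big(\frac12|\nabla u|^2-\frac{|u|^{p+1}}{p+1}\Big).
\]
Differentiating the identity $\int Z_j^{\alpha'}u=0$ gives
\begin{equation}\label{M}
\int Z_j^{\alpha'}\partial_{\xi_i^\alpha}u=-\delta_{ij}M_i^{\alpha\alpha'},\qquad M_i^{\alpha\alpha'}:=\int Z_i^{\alpha'}\partial_\alpha u .
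\end{equation}
By Step 2 of Proposition~\ref{tower}, $p\eps_i|u_i'|\ge c$ on the support of $Z_i^{\alpha'}$, while $\eps_i\nabla\phi$ is negligible there. So $p\eps_iM_i$ is, up to a negligible error, a multiple of the identity bounded away from $0$. By \eqref{proj} and \eqref{M},
\[
\partial_{\xi_i^\alpha}F=-\sum_{\alpha'}M_i^{\alpha\alpha'}c_i^{\alpha'} .
\]
Hence $\nabla F(\xi)=0$ if and only if $c=0$.

Now multiply \eqref{proj} by $\partial_\alpha u$ and integrate over $B_{\delta/2}(\xi_i)$. This gives the exact formula
\begin{equation}\label{poho}
\partial_{\xi_i^\alpha}F=\int_{\partial B_{\delta/2}(\xi_i)}\Big(\partial_\nu u\,\partial_\alpha u-\frac12|\nabla u|^2\nu_\alpha+\frac{|u|^{p+1}}{p+1}\nu_\alpha\Big).
\end{equation}
On this circle $u=\G+\phi$. By Proposition~\ref{reduction} we may replace $u$ by $\G$ and drop the last term, with an error that is negligible in $C^1$ with respect to $\xi$.

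In $B_i$ we have $p\G=-\Gamma_i\log r_i+h$, where
\[
h=\Gamma_iH(\cdot,\xi_i)+\sum_{j\ne i}\Gamma_jG(\cdot,\xi_j)
\]
is harmonic. The resulting integral does not depend on the radius. Letting the radius tend to $0$, we find that it equals $-2\pi p^{-2}\Gamma_i\partial_\alpha h(\xi_i)$. Let $K_p=-p^2F/\pi+\text{const}$. Then, up to an error negligible in $C^1(\overline\D)$,
\begin{equation}\label{gradK}
\nabla_{\xi_i}K_p=\Gamma_i^2\nabla R(\xi_i)+2\sum_{j\ne i}\Gamma_i\Gamma_j\nabla_xG(\xi_i,\xi_j).
\end{equation}
With a suitable choice of the constant, $K_p\to K$ in $C^2(\overline\D)$. This proves $i)$.

Let $\xi$ be a critical point, and let $Q$ be the form with $q=f'(u)$. By \eqref{M}, the $2k$ functions $\partial_{\xi_i^\alpha}u$ span a complement of $X_\xi$ in $H^1_0(\Omega)$. Differentiating \eqref{proj} at $c=0$ shows that this complement is $Q$-orthogonal to $X_\xi$. On it, $Q$ is represented by $D^2F=-\pi p^{-2}D^2K_p$. Now $ii)$ follows from Proposition~\ref{linear}.
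\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Take $k=1$, $m_1=m$ and $\kappa_1=1$, so that $K=\gamma_m^2R$ and $s=R(\xi)$. Choose $\D$ containing all the maximum points of $R$. For large $p$, $K_p$ attains its maximum over $\overline\D$ at an interior point $\xi_p$, and $R(\xi_p)\to\max R$. By \eqref{gradK}, $\nabla R(\xi_p)$ is negligible. Let $u_{m,p}=u_{p,\xi_p}$.

For $r_1\ge2\rho$, estimate \eqref{transplant} follows from \eqref{tail}. For $r_1\le2\rho$ it follows from \eqref{Ubounds} and \eqref{mismatch}, because $e^{-G}=e^{-s}r_1e^{O(\rho)}$. The convergence of $pu_{m,p}$ follows from Proposition~\ref{reduction}.

Pohozaev's identity gives $p\int_{\{r<1\}}|U_m|^{p+1}=\frac{\pi(p+1)}{2p}\gamma_{m,p}^2$. By \eqref{fpp}, $\int_\Omega|u_{m,p}|^{p+1}$ differs from $\int_{B_1}|u_1|^{p+1}$ by a negligible amount. This gives the limit of the energy.

It remains to describe the nodal set. Since $G(\cdot,\xi_p)\ge c\dist(\cdot,\partial\Omega)$ and $\phi$ is negligible in $C^1$ near $\partial\Omega$, we have $u_{m,p}>0$ where $r_1\ge\rho$. Where $r_1\le\rho$, both $u_{m,p}-u_1$ and $r_1\nabla(u_{m,p}-u_1)$ are negligible. The points of this disc at which $|u_1|\le\frac14$ lie in the necks. There $|A-Y|\ge\frac14$ by $(b)$, so $|r_1u_1'|\ge\beta/4$ by \eqref{ode}. Hence on each ray from $\xi_p$ the solution vanishes exactly $m-1$ times in $\{r_1\le\rho\}$, transversally. The nodal set therefore consists of $m-1$ disjoint smooth radial graphs.
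\end{proof}

\section{Isolated concentration -- proofs of Theorem~\ref{T3} and Corollary~\ref{C4}}\label{S5}

Let $u=u_p$ satisfy \eqref{I}. We pass to subsequences freely.

\subsection{Choice of the centres}
Let $\xi_i^*=\lim x_{i,p}$. Choose $\delta$ such that the closed discs $\overline B_{3\delta}(\xi_i^*)$ are disjoint, and contained in $\Omega$ whenever $\xi_i^*\in\Omega$. Let $z_i$ be a maximum point of $|u|$ in $\overline\Omega\cap\overline B_{2\delta}(\xi_i^*)$, and put $\mu_i^{-2}=p|u(z_i)|^{p-1}$.

We discard the indices for which $\mu_i\not\to0$. Some index remains, because $\|u\|_\infty^{p-1}\ge\lambda_1(\Omega)$. For the remaining indices $i=1,\dots,k$, \eqref{I} gives $|z_i-x_{i,p}|\le C\mu_i$. So, with $d(x)=\min_i|x-z_i|$,
\begin{equation}\label{I2}
p|u|^{p-1}\le C\sum_i\frac1{|x-z_i|^2+\mu_i^2},\qquad p|u|^p\le Cd^{-2-\beta}.
\end{equation}

Put $\delta_i=\min(\delta,\dist(z_i,\partial\Omega))$. Then $\tilde\mu_i:=\mu_i/\delta_i\to0$. Otherwise $u(z_i+\mu_ix)/u(z_i)$ would converge to a harmonic function in a half-plane which vanishes on the boundary and attains its maximum $1$. This is impossible.

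\subsection{The mass bound}

\begin{Lem}\label{mass}
Each $\xi_i^*$ lies in $\Omega$, and
\begin{equation}\label{logb}
p\int_\Omega|u|^p\le C,\qquad p|u|\le C(1+|\log d|).
\end{equation}
Around $z_i$, Proposition~\ref{tower} applies to $\pm u$ with some $T=O(\log p)$ and some number $m_i$ of bubbles. On $[T,\log\delta]$, $V$ is negligible and $p\bar u_t\to-\kappa_i\gamma_{m_i}$, where $\kappa_i=(-1)^{m_i-1}\mathrm{sign}\,u(z_i)$.
\end{Lem}

\begin{proof}
\emph{Step 1: a rough mass bound.} Consider the solution $\tilde u(x)=\delta_i^\beta u(z_i+\delta_ix)$ in the unit disc. It satisfies $V\le C$ and $|\tilde u|\le r^{-\beta}$. Let $n(t)$ be the $L^2(S^1)$-norm of $\tilde u$ minus its mean. By Wirtinger's inequality, $n''\ge n-Ce^{-\beta t}/p$ in the weak sense. Also $n(-\infty)=0$ and $n(0)\le C$. The maximum principle gives $n\le C(e^{-\beta t}/p+e^t)$. By local estimates, $p|y-Y|\le C$ for $t\le-\log p$.

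We claim that
\begin{equation}\label{rough}
p\int_{\{r<1\}}|\tilde u|^p\le C\log p .
\end{equation}
If $\tilde\mu_i\ge p^{-3}$, then $|\tilde u|\le C$ and the claim follows from \eqref{I2}.

Suppose that $\tilde\mu_i<p^{-3}$. We first show that the minimum of $\Theta$ on $J=[-2\log p,-\log p]$ tends to $0$. If $\Theta\ge\eta>0$ on $J$, then $Y$ has a constant sign there, say positive, and the oscillation of $pY$ on $J$ is bounded. But \eqref{ode} gives $(e^{-2\beta t}pY')'\le-c\eta$ on $J$, which is incompatible with this bound.

So Proposition~\ref{tower} applies to $\pm\tilde u$ with some $T_i\in J$. It gives $\log\tilde\mu_i\ge-Cp$, hence $|\tilde u|\le C$, and then
\begin{equation}\label{core}
p\int_{\{r<e^{T_i}\}}|\tilde u|^p\le C .
\end{equation}
Together with \eqref{I2} this proves \eqref{rough}.

\emph{Step 2: smallness outside the cores.} We claim that
\begin{equation}\label{small}
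p|u(x)|\le C(\log p)^2d(x)^{-\beta}\qquad\text{if }|x-z_j|\ge\delta_jp^{-3}\text{ for all }j .
\end{equation}
Write $\varrho=\dist(\cdot,\partial\Omega)$. The standard bound $G(x,z)\le C\log(1+\varrho(x)\varrho(z)|x-z|^{-2})$, see \cite{CZ}, implies
\[
G(x,z)\le C\log\Big(1+\frac{\min(\varrho(x),\varrho(z))}{|x-z|}\Big).
\]
In the formula $2\pi pu(x)=\int G(x,z)\,pf(u(z))\,dz$, consider the points $z$ whose nearest centre is $z_j$, and put $r=|x-z_j|$. The density is at most $C|z-z_j|^{-2-\beta}$. By \eqref{rough}, the mass in $B_{\delta_j}(z_j)$ is at most $C\delta_j^{-\beta}\log p$.
\begin{itemize}
\item On $\{|z-z_j|\ge r/2\}$ we use $\varrho(x)\le r+C\delta_j\le Cp^3r$. After scaling by $r$, the contribution is at most $Cr^{-\beta}(\log p)^2$.
\item On $\{|z-z_j|<r/2\}$, if $r\le\delta_j$, then $G\le C\log p$. The contribution is at most $C\delta_j^{-\beta}(\log p)^2\le Cr^{-\beta}(\log p)^2$.
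\item On the same set, if $r>\delta_j$, then $G\le C(\delta_j+|z-z_j|)/r$. The contribution is at most $C(\delta_j^{1-\beta}r^{-1}\log p+r^{-\beta})\le Cr^{-\beta}\log p$.
\end{itemize}
This proves \eqref{small}.

If $\tilde\mu_i\ge p^{-3}$, then $|\tilde u|\ge1-o(1)$ on $r=p^{-3}$, by the Harnack argument in Step 2 of Proposition~\ref{tower}. This contradicts \eqref{small}. So $\tilde\mu_i<p^{-3}$ and \eqref{core} holds for every $i$. By \eqref{small}, $p|u|^p\le e^{-p}d^{-2-\beta}$ outside the cores $\{|x-z_i|<\delta_ie^{T_i}\}$, and $Y(T_i)\to0$. By $(c)$ and \eqref{ode},
\begin{equation}\label{flux}
\frac p{2\pi}\int_{\{r<e^{T_i}\}}f(\tilde u)\to\kappa_i\gamma_{m_i}\ne0 .
\end{equation}

\emph{Step 3: no concentration at the boundary.} Suppose that $\delta_i\to0$. The rescaled domains converge to a half-plane $\Pi$, whose boundary is at distance $1$ from the origin. Consider the representation formula for $p\tilde u$ on compact subsets of $\Pi\setminus\{0\}$. The complement of the cores contributes $o(1)$, by the computation of Step 2. A core $j\ne i$ contributes at most $C\delta_i^\beta\delta_j^{-\beta}\min(\delta_i,\delta_j)\le C\delta_i$.

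So, by \eqref{core} and \eqref{flux}, $p\tilde u\to\kappa_i\gamma_{m_i}G_\Pi(\cdot,0)$ locally uniformly in $\Pi\setminus\{0\}$, and hence in $C^1_{\rm loc}$. For the exact solution $\tilde u$, the boundary integral in \eqref{poho} over $\{r=\frac12\}$ vanishes. In the limit we get $\nabla_xH_\Pi(0,0)=0$. This is false, since $H_\Pi(x,0)=\log|x-x^*|$, where $x^*$ is the reflection of $0$.

Thus $\delta_i=\delta$ for all $i$. The mass bound follows from \eqref{core}, and $u$ is bounded. The pointwise bound in \eqref{logb} follows from the representation formula, by splitting the integral at $|z-x|=d(x)/2$. The last assertions follow from \eqref{small} and \eqref{flux}.
\end{proof}

\subsection{Exponential closeness to a radial solution}
We fix $i$ and use polar coordinates centred at $z_i$.

\begin{Lem}\label{nonrad}
In $B_\delta(z_i)$ we have $|u-\bar u|\le Cr^{1/2}$.
\end{Lem}

\begin{proof}
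The function $\omega=\partial_\theta u$ solves $-\Delta\omega=f'(u)\omega$ and has zero circular means. Since $\nabla u(z_i)=0$, also $\nabla\omega(z_i)=0$. It suffices to bound $\Lambda=\sup r^{-1/2}|\omega|$.

Suppose that $\Lambda\to\infty$, the supremum being attained at $t=t_p$. Since $\omega$ is bounded away from $z_i$, we have $t_p\to-\infty$. The functions
\[
\omega_p=\frac{\omega(t_p+\cdot)}{\Lambda e^{t_p/2}}
\]
converge on the cylinder to some $\omega_\infty\not\equiv0$ with $|\omega_\infty|\le e^{t/2}$ and $\Delta\omega_\infty+V_\infty\omega_\infty=0$. By $(a)$, $V_\infty$ is either $0$ or a translate of $2a_j^2\sech^2(a_jt)$.

A nonzero Fourier coefficient of $\omega_\infty$ has order $n\ge1$ and solves $g''=(n^2-V_\infty)g$. At each end it behaves like $e^{nt}$ or $e^{-nt}$. The bound $|g|\le Ce^{t/2}$ forces it to decay at both ends. So $-n^2$ is an eigenvalue, which means that $n=a_j$. By Lemma~\ref{Laj}, $j=0$ and $n=1$. Thus $t_p-t_0$ is bounded and
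\[
\omega_\infty=\sech(t-t^*)(c_1\cos\theta+c_2\sin\theta).
\]
In the variable $x=e^{t+i\theta}$, the $\omega_p$ are then locally bounded solutions of equations with bounded potentials, also near $x=0$. They therefore converge in $C^1$ near $0$. Hence $\nabla\omega_\infty(0)=0$, so $c_1=c_2=0$, a contradiction.
\end{proof}

From now on we consider the type $(m_i,\kappa_i)$ given by Lemma~\ref{mass}, and a set $\D$ containing $\xi^*$. By \eqref{logb} we may decrease $b$ so that $|u|\le\frac12$ where $d\ge\rho^2$.

\begin{Lem}\label{close}
$\|u-\W_z\|_\infty$ is negligible, where $z=(z_1,\dots,z_k)$.
\end{Lem}

\begin{proof}
We have $\bar u_{tt}+r^2f(\bar u)=h$, where $h=r^2\big(f(\bar u)-\overline{f(u)}\big)$. For $r\le\rho$, Lemma~\ref{nonrad} gives $|h|\le C\rho^{1/2}\max_\theta V$. For $r\ge\rho$ we have $|h|\le C2^{-p}$. Thus $|h|\le e^{-cp}\min(1,r^2/\mu_i^2)$.

Let $\hat u$ be the exact radial solution with $\hat u(z_i)=u(z_i)$. The difference $g=\bar u-\hat u$ solves $g''+Pg=h$. As long as $|g|\le1/p$,
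\[
0\le P\le pr^2\big(|\bar u|+1/p\big)^{p-1}\le C\max_\theta V+r^2 .
\]
By Lemma~\ref{gron} and continuity, $g$ and $g'$ are negligible up to $r=\delta$.

By $(b)$, $\hat u$ has exactly $m_i-1$ zeros before the last neck, and $r^\beta\hat u$ is monotone on that neck. On $[T,\log\delta]$ we have $p\hat u_t\to-\kappa_i\gamma_{m_i}$, and $p\hat u(\delta)$ is bounded by \eqref{logb}. The slope stays the same for a bounded time after $\log\delta$, since $f(\hat u)$ is negligible there. So the $m_i$-th zero of $\hat u$ is $r=e^{s_i'}$ with $s_i'$ bounded. This means that $\hat u$ is the function $u_i$ of Section~\ref{S3}, with centre $z_i$ and parameter $s_i'$. Let $\Gamma_i'$ be the corresponding coefficient.

By \eqref{tail},
\[
\frac1{2\pi}\int_{B_{\rho^2}(z_j)}f(u)=-\bar u_t\big|_{r=\rho^2}
\]
equals $\Gamma_j'/p$ up to a negligible error. For $d(x)\ge\rho$ and $z'\in B_{\rho^2}(z_j)$ we have $G(x,z')=G(x,z_j)+O(\rho)$. Hence the representation formula shows that
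\[
u-\frac1p\sum_j\Gamma_j'G(\cdot,z_j)\quad\text{is negligible where }d\ge\rho .
\]
We average this over $\partial B_\delta(z_i)$ and compare with $\hat u$, using \eqref{tail}. We find that $s'$ satisfies \eqref{match} up to a negligible error. By the contraction property, $s'-s(z)$ is negligible.

Finally, where $|x-z_i|\le2\rho$, $u-\hat u$ is negligible by Lemma~\ref{nonrad}. With \eqref{Ubounds}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
We move the centres slightly in order to satisfy the constraints. For $\eta\in\IR^2$ with $|\eta|\le1$, let
\[
\Phi_i(\eta)=p\int_{\IR^2}\zeta(|x|)\frac x{|x|}\,u\big(z_i+\eps_i(\eta+x)\big)\,dx .
\]
By Lemma~\ref{close}, replacing $u$ by $u_i$ changes $\Phi_i$ by an amount negligible in $C^2$. The map so obtained vanishes at $\eta=0$ and is bounded in $C^2$. As in the proof of Theorem~\ref{T2}, its differential at $0$ is a multiple of the identity bounded away from $0$. So $\Phi_i$ has a negligible zero $\eta_i$.

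Put $\xi_i=z_i+\eps_i\eta_i$. Then $u\in X_\xi$, and $\|\W_\xi-\W_z\|_\infty$ is negligible by \eqref{Ubounds}. Hence $\phi=u-\W_\xi$ belongs to $X_\xi$, is negligible, and $u$ satisfies \eqref{proj} with $c=0$. By the uniqueness in Proposition~\ref{reduction}, $u=u_{p,\xi}$. By Theorem~\ref{T2}, $\nabla K_p(\xi)=0$, and in the limit $\nabla K(\xi^*)=0$.
\end{proof}

Conversely, by \eqref{fpp}, every $u_{p,\xi}$ satisfies \eqref{I}.

\begin{proof}[Proof of Corollary~\ref{C4}]
Since $K_p\to K$ in $C^2$, for large $p$ the function $K_p$ has exactly one critical point near $\xi^*$. Its Hessian there is nondegenerate and has the same signature as $D^2K(\xi^*)$. With Theorem~\ref{T2}, this gives $i)$.

If $\Omega$ is convex, the Hessian of $R$ is negative definite by a theorem of Caffarelli and Friedman \cite{CF}. So $R$ has a unique critical point, which is a nondegenerate maximum. The first part of $ii)$ follows from Theorem~\ref{T2}. If the second part failed along a sequence $p\to+\infty$, then Theorem~\ref{T3} with $n=1$, together with $i)$, would give $u=\pm u_{m,p}$ along a subsequence. This is a contradiction.
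\end{proof}

\begin{thebibliography}{99}

\bibitem{ADI} A.~L. Amadori, F.~De Marchis, I.~Ianni, Morse index computation for radial solutions of the H\'enon problem in the disk, arXiv:2102.13553.

\bibitem{BF} C.~Bandle, M.~Flucher, Harmonic radius and concentration of energy; hyperbolic radius and Liouville's equations, \emph{SIAM Rev.} 38 (1996).

\bibitem{BIP} L.~Battaglia, I.~Ianni, A.~Pistoia, New solutions for the Lane--Emden problem in planar domains, \emph{J. Funct. Anal.} (2025), arXiv:2407.15742.

\bibitem{CF} L.~Caffarelli, A.~Friedman, Convexity of solutions of semilinear elliptic equations, \emph{Duke Math. J.} 52 (1985).

\bibitem{CCD} J.~Chen, W.~Chen, S.~Deng, Multi-bubble solutions for an exponential biharmonic Neumann problem in dimension four, arXiv:2611.20727.

\bibitem{CL} W.~Chen, C.~Li, Classification of solutions of some nonlinear elliptic equations, \emph{Duke Math. J.} 63 (1991).

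\bibitem{CLZ} Z.~Chen, H.~Li, H.~Zhao, Symmetry and uniqueness of low-energy nodal solutions for the Lane--Emden equation in the disk, arXiv:2611.35603.

\bibitem{CZ} K.~L. Chung, Z.~Zhao, \emph{From Brownian Motion to Schr\"odinger's Equation}, Springer, 1995.

\bibitem{DGIP} F.~De Marchis, M.~Grossi, I.~Ianni, F.~Pacella, Morse index and uniqueness of positive solutions of the Lane--Emden problem in planar domains, \emph{J. Math. Pures Appl.} 128 (2019).

\bibitem{DIP1} F.~De Marchis, I.~Ianni, F.~Pacella, Sign changing solutions of Lane Emden problems with interior nodal line and semilinear heat equations, \emph{J. Differential Equations} 254 (2013).

\bibitem{DIP2} F.~De Marchis, I.~Ianni, F.~Pacella, Asymptotic analysis and sign-changing bubble towers for Lane--Emden problems, \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem{DIP3} F.~De Marchis, I.~Ianni, F.~Pacella, Exact Morse index computation for nodal radial solutions of Lane--Emden problems, \emph{Math. Ann.} 367 (2017).

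\bibitem{DT} O.~Druet, P.-D. Thizy, Multi-bump analysis for Trudinger--Moser nonlinearities I, \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem{EMP1} P.~Esposito, M.~Musso, A.~Pistoia, Concentrating solutions for a planar elliptic problem involving nonlinearities with large exponent, \emph{J. Differential Equations} 227 (2006).

\bibitem{EMP2} P.~Esposito, M.~Musso, A.~Pistoia, On the existence and profile of nodal solutions for a two-dimensional elliptic problem with large exponent in nonlinearity, \emph{Proc. Lond. Math. Soc.} 94 (2007).

\bibitem{GGP} M.~Grossi, C.~Grumiau, F.~Pacella, Lane Emden problems with large exponents and singular Liouville equations, \emph{J. Math. Pures Appl.} 101 (2014).

\bibitem{GILY} M.~Grossi, I.~Ianni, P.~Luo, S.~Yan, Non-degeneracy and local uniqueness of positive solutions to the Lane--Emden problem in dimension two, \emph{J. Math. Pures Appl.} 157 (2022).

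\bibitem{ILY} I.~Ianni, P.~Luo, S.~Yan, Morse index, topological degree and local uniqueness of multi-spikes solutions to the Lane--Emden problem in dimension two, 2025.

\bibitem{IS} I.~Ianni, A.~Salda\~na, Sharp asymptotic behavior of radial solutions of some planar semilinear elliptic problems, \emph{J. Differential Equations} 304 (2021).

\bibitem{PaRi} F.~Pacard, T.~Rivi\`ere, \emph{Linear and Nonlinear Aspects of Vortices}, Birkh\"auser, 2000.

\bibitem{PR} A.~Pistoia, T.~Ricciardi, New sign-changing solutions for the 2D Lane--Emden problem with large exponents, arXiv:2312.07164.

\bibitem{PT} J.~Prajapat, G.~Tarantello, On a class of elliptic problems in $\IR^2$: symmetry and uniqueness results, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 131 (2001).

\bibitem{WWWZ} K.~Wang, J.~Wei, K.~Wu, H.~Zhao, On bubble tree convergence in the two-dimensional Lane--Emden problem, arXiv:2612.16443.

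\end{thebibliography}

\end{document}
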